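\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,times}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\title{Fantappi\`e transform on the complexified boundary
and the Khavinson--Shapiro conjecture for plane domains.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^2$ be a bounded domain such that every polynomial agrees on $b\Omega$ with a function
harmonic in the whole plane. We prove that $b\Omega$ is an ellipse. The boundary is not assumed to be smooth or
algebraic. This establishes the conjecture of Khavinson and Shapiro in dimension two, both for polynomial and for
entire data. The proof turns solvability of the Dirichlet problem into a uniqueness property of Fantappi\`e
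transforms of functionals on the complexification of $b\Omega$.
\end{abstract}

\section{Introduction.}

Analytic continuation of solutions of the Dirichlet problem has been studied by Khavinson, Shapiro \cite{KS},
Ebenfelt \cite{E}, Hansen, Shapiro \cite{HS}, Chamberland, Siegel \cite{CS}, Render \cite{R}, Lundberg \cite{L},
and others (see \cite{KL}). In an ellipsoid polynomial data have polynomial solutions, and by \cite{KS} entire data
have entire solutions. Khavinson and Shapiro conjectured that no other bounded domain has either property.
The partial results known to us concern algebraic boundaries and need a further hypothesis. In \cite{R,LR} it is a
condition on the homogeneous parts of the defining polynomial, in \cite{KSt} a bound on the degrees of the solutions,
and in \cite{E,HS,L} the boundary belongs to a special class of curves. To our knowledge the conjecture has
remained open even for polynomial solutions in the plane.

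Here we prove the conjecture in the plane, under a hypothesis weaker than either property. Our setting resembles
that of Henkin and Polyakov \cite{HP}. They treat a boundary value problem with constant coefficients by means of
residual functionals on a variety and the Fantappi\`e transform \cite{Ma}, and they recover the transform from its values
on a part of the dual domain. We consider similar functionals on the complexification $V$ of
$b\Omega$. Solvability of the Dirichlet problem forces the transform of a residual functional on $V$ to be
determined by its values on two lines, which correspond to the characteristics of the Laplacian. When $b\Omega$ is not
an ellipse, we construct a functional for which this fails.

We identify $\R^2$ with $\C$, and $\C$ with the real plane $\{w=\bar z\}$ in $\C^2$. A domain is a nonempty
connected open set, and circles count as ellipses.

\begin{theorem}\label{Main}
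Let $\Omega\subset\C$ be a bounded domain. Suppose that every real polynomial in $x,y$ coincides on $b\Omega$ with
a function harmonic in $\C$. Then $b\Omega$ is an ellipse.
\end{theorem}

{\bf Remarks.}
\begin{itemize}
\item
The hypothesis holds if all polynomial data have polynomial solutions, and also if all entire data have entire
solutions. In the second case the curve $V$ may a priori be transcendental.
\item
The proof uses the factorization of the plane Laplacian. It does not settle the conjecture in $\R^n$ for $n\geq3$.
\end{itemize}

Theorem~\ref{Main} has a consequence for the Bergman polynomials $P_0,P_1,\dots$ of $\Omega$, that is, the
polynomials in $z$ with $\deg P_n=n$ that are orthonormal with respect to area. The connection is due to Putinar,
Stylianopoulos \cite{PS} and Khavinson, Stylianopoulos \cite{KSt}, who treated recurrences with a bounded number of terms.

\begin{corollary}\label{Cor}
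Let $\Omega$ be a Jordan domain. Suppose that for every $m$ we have $\int_\Omega zP_n\overline{P_m}\,dA=0$ for all
sufficiently large $n$. Then $b\Omega$ is an ellipse.
\end{corollary}

The proof of Theorem~\ref{Main} has two main parts. Proposition~\ref{NoChain} uses the Fantappi\`e transform to
exclude certain infinite chains of points of $V$. Proposition~\ref{TwoSheets} shows that such a chain exists as
soon as a certain part of $V$ has three sheets. Our chains are the complex ``lightning bolts'' of \cite{HS,L}, where
closed ones serve as obstructions. We also use a uniqueness theorem of Beurling \cite{B}, a length--area argument of the
kind applied to coding trees in holomorphic dynamics (cf.\ \cite{Pr}), and a standard count of words with forbidden
subwords (cf.\ \cite{M}).

\section{Fantappi\`e transform on the complexified boundary.}\label{Transform}

From now on $\Omega$ satisfies the hypothesis of Theorem~\ref{Main}. By linearity, for every $p\in\C[z,w]$ there are
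entire functions $f_p,g_p$ with $p(z,\bar z)=f_p(z)+g_p(\bar z)$ on $b\Omega$. For $p=zw$ we denote them by $f,g$,
and we may take $g(w)=\overline{f(\bar w)}$. The function
$$\tau(z)=2\,\mathrm{Re}f(z)-|z|^2$$
vanishes on $b\Omega$ and satisfies $\Delta\tau=-4$. Hence $\Omega$ is a connected component of $\{\tau>0\}$.
We call $\zeta\in b\Omega$ {\it smooth} if $d\tau(\zeta)\neq0$. Near such a point $b\Omega$ is the analytic arc
$\{\tau=0\}$.

Let $V\subset\C^2$ be the union of those irreducible components of the curve $\{f(z)+g(w)=zw\}$ that pass through a
point $(\zeta,\bar\zeta)$ with $\zeta\in b\Omega$ smooth. Each of these components contains an arc of such points, so
\begin{equation}\label{Identity}
p(z,w)=f_p(z)+g_p(w)\quad\text{on }V\text{ for every }p\in\C[z,w].
\end{equation}
The curve $V$ is closed, is invariant under $(z,w)\mapsto(\bar w,\bar z)$, and contains no line $z=\mathrm{const}$ or
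$w=\mathrm{const}$. By the Weierstrass preparation theorem, both coordinate projections are open on every local
branch of $V$ and have locally bounded valence.

We write $z\sim z'$ if $(z,\overline{z'})\in V$. This relation is symmetric, and by a {\it class} we mean a class of
the equivalence relation that it generates. Let ${\cal G}$ be the bipartite graph with vertex set $\C\times\{0,1\}$ in which
$(z,0)$ is joined to $(z',1)$ when $z\sim z'$. Its edges are the points of $V$. A {\it chain} is a finite or
infinite sequence $(z_k)$ with $z_{k-1}\sim z_k$. It is {\it reduced} if $z_{k+1}\neq z_{k-1}$ for all $k$. We
regard it as the walk $(z_k,\,k\bmod 2)$ in ${\cal G}$, with edges
$$t_k=(z_{k-1},\bar z_k)\ \text{ for odd }k,\qquad t_k=(z_k,\bar z_{k-1})\ \text{ for even }k.$$
From \eqref{Identity} we get
\begin{equation}\label{Telescope}
\sum_{k=1}^n(-1)^{k-1}p(t_k)=\begin{cases}f_p(z_0)-f_p(z_n),&n\text{ even},\\
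f_p(z_0)+g_p(\bar z_n),&n\text{ odd}.\end{cases}
\end{equation}

\begin{lemma}\label{Forest}
The graph ${\cal G}$ has no cycles, so the edges of a reduced chain are pairwise distinct. No reduced chain of
positive length has both ends in $\Omega$. In particular, each class contains at most one point of $\Omega$.
\end{lemma}

{\bf Proof.} For a cycle the right-hand side of \eqref{Telescope} vanishes for all $p$. This is impossible, since
polynomials take arbitrary values on a finite set.

Now let $z_0,\dots,z_n$ be reduced, with $n\geq1$ and $z_0,z_n\in\Omega$. Put
$\Gamma=\{(\zeta,\bar\zeta):\zeta\in b\Omega\}$. The harmonic function $u_p=f_p(z)+g_p(\bar z)$ is bounded in $\Omega$
by $\max_\Gamma|p|$, and $f_p'=\partial u_p/\partial z$. Integrating along a fixed path from $z_0$ to $z_n$ in $\Omega$,
we see that the right-hand side of \eqref{Telescope} is at most $C\max_\Gamma|p|$ in modulus, with $C$
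independent of $p$.

The set $\Gamma$ is a compact subset of the real plane, hence polynomially convex, and $t_1\notin\Gamma$. Choose
polynomials $q,r$ with $q(t_1)=r(t_1)=1$, $|q|\leq1/2$ on $\Gamma$, and $r(t_k)=0$ for $k>1$. Taking $p=q^Nr$ and
letting $N\to\infty$, we get $1\leq0$. \qed

\medskip
Let $G\subset\C^2$ be a closed ball centered at the origin. For an analytic functional $\mu$ on $G$ we consider the
Fantappi\`e transform
$${\cal F}\mu(\xi)=\Big\langle\mu,\frac1{\xi_0+\xi_1z+\xi_2w}\Big\rangle$$
near $\xi=(1,0,0)$. We call $\mu$ {\it residual on $V$} if it annihilates all entire functions vanishing on $V$.
If $V$ is algebraic, ${\cal F}\mu$ then solves the differential equation associated with $V$ in \cite{HP}.

\begin{proposition}\label{Unique}
If $\mu$ is residual on $V$, and ${\cal F}\mu$ vanishes for $\xi_1=0$ and for $\xi_2=0$, then ${\cal F}\mu\equiv0$.
\end{proposition}

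{\bf Proof.} The Taylor coefficients of ${\cal F}\mu(1,\xi_1,\xi_2)$ are nonzero multiples of the moments
$\langle\mu,z^aw^b\rangle$. By assumption $\mu$ annihilates all $z^a$ and all $w^b$, hence also the entire functions
$f_p(z)$ and $g_p(w)$. By \eqref{Identity} it annihilates every polynomial $p$. \qed

\medskip
A {\it moving chain} is a sequence of holomorphic germs $t_k:(\C,\zeta_0)\to V$, $k\in\Z$, with the following
properties. The germs $t_{2i},t_{2i+1}$ have the same first coordinate, and the germs $t_{2i-1},t_{2i}$ have the same
second coordinate. The points $t_k(\zeta_0)$ are pairwise distinct and form a bounded set. All derivatives
$t_k'(\zeta_0)$ are nonzero.

\begin{proposition}\label{NoChain}
No moving chain satisfies either of the following conditions:
\begin{enumerate}
\item[(i)] $\sum_k|t_k'(\zeta_0)|<\infty$, and $t_k(\zeta_0)$ has a limit as $|k|\to\infty$;
\item[(ii)] $|t_k'(\zeta_0)|\leq C\theta^{|k|}$ for some $C$ and some $\theta<1$.
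\end{enumerate}
\end{proposition}

{\bf Proof.} Take a ball $G$ containing the closure of $\{t_k(\zeta_0)\}$ in its interior. In both cases the sum of
residues
$$\langle\mu,h\rangle=\sum_{k\in\Z}(-1)^k\,\mathrm{res}_{\zeta_0}\frac{h(t_k(\zeta))\,d\zeta}{(\zeta-\zeta_0)^2}
=\sum_{k\in\Z}(-1)^k(h\circ t_k)'(\zeta_0)$$
converges absolutely and defines a functional on $G$, residual on $V$. If $h$ depends only on $z$ or only on $w$, the
terms cancel in pairs. Proposition~\ref{Unique} therefore gives ${\cal F}\mu\equiv0$.

Put $l(z,w)=z+\lambda w$. For all but countably many $\lambda$ the points $a_k=l(t_k(\zeta_0))$ are distinct and the
numbers $c_k=(-1)^kl(t_k'(\zeta_0))$ are nonzero. For large $|s|$ we have
${\cal F}\mu(s,-1,-\lambda)=\sum c_k(s-a_k)^{-2}$. Integrating in $s$, we find that
$$F(s)=\sum_k\frac{c_k}{s-a_k}$$
vanishes near infinity. In case (i) the function $F$ is holomorphic outside a countable compact set, so it vanishes
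identically there. But it has a pole at each isolated point $a_k$, a contradiction. In case (ii) we renumber the
terms and obtain a contradiction from the following theorem of Beurling \cite{B} (see also \cite{RS}), whose proof we
include.

\begin{lemma}\label{Beurling}
Let $(a_n)_{n\geq1}$ be a bounded sequence of distinct points, and let $|c_n|\leq C\theta^n$ with $0<\theta<1$.
If $F(s)=\sum c_n/(s-a_n)$ vanishes near infinity, then all $c_n$ are zero.
\end{lemma}

{\bf Proof.} Suppose not. The series converges in $L^1_{loc}$ and $\bar\partial F=\pi\sum c_n\delta_{a_n}\neq0$, so
$F\neq0$ on a set of positive measure. Write the $N$-th partial sum as $F_N=R_N/Q_N$, where
$Q_N=\prod_{n\leq N}(s-a_n)$. On each compact set the $L^1$ norm of $F-F_N$ is $O(\theta^N)$. By the Borel--Cantelli
lemma, for almost every $s$ we have $|F(s)-F_N(s)|\leq\theta^{N/2}$ for all large $N$.

The subharmonic functions $N^{-1}\log|Q_N|$ and $N^{-1}\log|R_N|$ are locally uniformly bounded above. The first are
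nonnegative near infinity, so a subsequence converges in $L^1_{loc}$ and almost everywhere to a subharmonic
function $v_1$. The difference of the two sequences tends to $0$ almost everywhere on $\{F\neq0\}$. Hence a further
subsequence of the second converges in the same sense to a subharmonic function $v_2$.

The function $v=v_2-v_1$ belongs to $W^{1,1}_{loc}(\C)$. Almost everywhere, $v=0$ on $\{F\neq0\}$ and
$v\leq\frac12\log\theta$ on $\{F=0\}$. Thus $\max(v,\frac12\log\theta)$ is a Sobolev function that takes exactly two
values, each on a set of positive measure. This is impossible. The lemma and Proposition~\ref{NoChain} are proved. \qed

\medskip
As a first application we exclude singular boundary points.

\begin{proposition}\label{Smooth}
All points of $b\Omega$ are smooth, $b\Omega$ is a Jordan curve, and $V$ is irreducible.
\end{proposition}

{\bf Proof.} Suppose that $0\in b\Omega$ and $d\tau(0)=0$. Since $\Delta\tau<0$, after a rotation we have
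$\tau_{yy}(0)<0$ and $\tau_{xy}(0)=0$. The preparation theorem gives
$$\tau=-e(x,y)\big((y-a(x))^2-b(x)\big),\qquad e>0,\quad a(x)=O(x^2),\quad b(x)=O(x^2),$$
with real-analytic $e,a,b$. Near $0$ the set $\{\tau>0\}$ consists of at most two horns, and $\Omega$ contains one of
them. After a further rotation by $\pi$, if necessary, this is the horn $\{x>0,\ |y-a(x)|<\sqrt{b(x)}\}$, where
$b(x)=b_0x^\nu+\cdots$, $b_0>0$, $\nu\geq2$. Its sides consist of smooth points of $b\Omega$ and are parametrized, for
small $s>0$, by
$$Z_\pm(s)=s^2+i\Big(a(s^2)\pm\sqrt{b(s^2)}\Big).$$
These functions extend holomorphically to $s=0$, and $Z_\pm=\varphi_\pm^2$ with conformal germs $\varphi_\pm$ satisfying
$\mathrm{Re}\,\varphi_\pm'(0)>0$. By the identity theorem $Z_\pm(s)\sim Z_\pm(\bar s)$ for all small complex $s$. So the
anticonformal involutions $\sigma_\pm(u)=\varphi_\pm\big(\overline{\varphi_\pm^{-1}(u)}\big)$ satisfy
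$u^2\sim\sigma_\pm(u)^2$.

Put $h=\sigma_+\circ\sigma_-$. Then $h'(0)=e^{i\alpha}$, where $\alpha=2\arctan\sqrt{b_0}\in(0,\pi)$ if $\nu=2$, and
$\alpha=0$ if $\nu>2$. The two sides of the horn are different, so $h\neq\pm\mathrm{id}$. It follows that
$\sigma_+(u)^2\neq\sigma_-(u)^2$ for small $u\neq0$. Given $u_0\neq0$, set $u_{2n}=h^n(u_0)$ and
$u_{2n+1}=\sigma_-(u_{2n})$. Then $z_k=u_k^2$ is a reduced chain as long as the $u_k$ remain small.

If $\nu=2$, the horn is asymptotic to a sector around the positive axis. Choose $n\geq1$ with $e^{in\alpha}$ close to
$1$, and then a small $u_0>0$. Both $z_0$ and $z_{2n}$ lie in the horn, contrary to Lemma~\ref{Forest}.

If $\nu>2$, then $h(u)=u+cu^{m+1}+\cdots$ with $c\neq0$ and $m\geq1$. By the Leau--Fatou flower theorem
\cite[\S10]{Mi}, any neighborhood of $0$ contains the full two-sided orbit of some point $u_0\neq0$ lying in both an
attracting and a repelling petal, and for this orbit $mnc\,u_{2n}^m\to-1$ as $n\to\pm\infty$. Thus
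$h'(u_{2n})=1-\frac{m+1}{mn}+o(1/|n|)$, and so $|(h^n)'(u_0)|=|n|^{-1-1/m+o(1)}$. The edges of the chain $(z_k)$, as
functions of $u_0$, form a moving chain satisfying (i). This contradicts Proposition~\ref{NoChain}.

Therefore $b\Omega$ is a finite union of disjoint analytic Jordan curves. In a bounded component of
$\C\setminus\overline\Omega$ the superharmonic function $\tau$ would be positive, whereas $\tau$ changes sign across
$b\Omega$. So there is only one curve, and $V$ has only one component. \qed

\section{Continuation of chains and the number of sheets.}\label{Sheets}

A point of $V$ is {\it regular} if near it $V$ is a graph over each of the two axes. The other points form a discrete set,
and all points of $\Gamma$ are regular. Near $\Gamma$ the relation $\sim$ is the Schwarz reflection in $b\Omega$.

Let $O$ be the union of the classes that meet $\overline\Omega$. We shall see that $O$ is open. Let $W$ be the
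component of $O$ containing $\overline\Omega$, and let $B$ be the irreducible component of $V\cap(W\times\C)$
containing $\Gamma$. This section is devoted to the following statement.

\begin{proposition}\label{TwoSheets}
Every fiber of the projection $B\to W$ has at most two points.
\end{proposition}

Let $E$ be the union of the classes containing the first coordinate of a non-regular point of $V$. This set is
countable, and every edge of a chain starting outside $E$ is regular. Let $T_z$ be the component of $(z,0)$ in
${\cal G}$. By Lemma~\ref{Forest} it is a tree, and its vertices $a$ correspond to the finite reduced chains starting at $z$.
We denote by $z_a$ the last point of the chain $a$. For $z\notin E$ it extends to a conformal or anticonformal germ
at $z$, and we write $|z_a'|$ for the modulus of its derivative.

On $\C$ we use the metric $\rho(z)|dz|$, where
$$\rho(z)=\frac1{(|z|+2)\log(|z|+2)}.$$
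It is complete and has finite area. For $z\in O\setminus E$ put
$$M(z)=\sum_{a\in T_z}\rho(z_a)^2|z_a'|^2.$$

\begin{lemma}\label{Area}
The set $O$ is open, and $M\in L^1_{loc}(O)$.
\end{lemma}

{\bf Proof.} Fix a chain from $z_0\in O$ to $\overline\Omega$. The projections of $V$ are open and of locally bounded
valence. So there are a neighborhood $U$ of $z_0$ and a number $N_0$ such that each $z\in U$ is joined to a point $x$
near the end of this chain, with each $x$ serving at most $N_0$ points $z$. If $x\notin\overline\Omega$, we replace it by
its Schwarz reflection. Then $x\in\overline\Omega$, and each $x$ serves at most $2N_0$ points. In particular $U\subset O$.

If the class of $z$ does not meet $b\Omega$, then $x$ is its only point in $\Omega$, by Lemma~\ref{Forest}. Hence for a
compact set $K\subset O$ there is $N$ such that every class disjoint from $b\Omega$ has at most $N$ points in $K$. The
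classes meeting $b\Omega$ fill a set of zero area, since it is covered by $E$ and countably many analytic arcs. Two
points of $\C$ are joined by at most two reduced chains, one of each parity. A change of variables in each term of $M$
now gives $\int_KM\,dA\leq2N\int_\C\rho^2dA<\infty$. \qed

\medskip
Call a horizontal or vertical line {\it admissible} if it avoids $E$ and $M$ is integrable over its intersection with
every compact subset of $O$. By Fubini's theorem almost all such lines are admissible. An {\it admissible path} is a path
in $O$ made of finitely many segments of admissible lines.

\begin{lemma}\label{Transport}
Let $\gamma$ be an admissible path from $v$ to $v'$. Every finite reduced chain starting at $v$ can be continued along $\gamma$,
and this defines an isomorphism $T_v\to T_{v'}$. If $\ell_\gamma(a)$ is the $\rho$-length of the path described by $z_a$, then
$\sum_{a\in T_v}\ell_\gamma(a)^2<\infty$.
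\end{lemma}

{\bf Proof.} Suppose that a chain has been continued over a half-open initial piece of $\gamma$. Each of its points
travels a $\rho$-length at most $\int_\gamma\sqrt M\,|dz|<\infty$, and so has a limit in $\C$. Since $V$ is closed, the
limits form a chain. It starts outside $E$, so its edges are regular. The continuation therefore extends, and by
uniqueness of the local branches the chain stays reduced. The reversed path gives the inverse map. Finally, the
Cauchy--Schwarz inequality gives $\sum_a\ell_\gamma(a)^2\leq|\gamma|\int_\gamma M\,|dz|$. \qed

\begin{lemma}\label{Grid}
Let ${\cal L}$ be a family containing almost all horizontal and almost all vertical lines, and call their intersection points
nodes. Let $Y\subset V$ be a connected open set of regular points that meets $\Gamma$. Then every point of $Y$ lying over a node
can be joined to $\Gamma$ by a path in $Y$ whose projection to the $z$-plane consists of finitely many segments of lines of ${\cal L}$.
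\end{lemma}

{\bf Proof.} Cover $Y$ by open sets that project homeomorphically onto squares with sides parallel to the axes. Any two
nodes of a square are joined in it by two segments of the required kind, and two overlapping sets of the cover
have a common point over a node. By connectedness we reach a set of the cover that meets $\Gamma$. In the corresponding square some
line of ${\cal L}$ crosses $b\Omega$ near the projection of a point of $\Gamma$, and we end the path there. \qed

\medskip
The last lemma is combinatorial. A {\it word} is a sequence of letters $1,2,3$ in which adjacent letters are
different, and $|\alpha|$ denotes its length. A subword consists of consecutive letters. We fix $\theta=9/10$.

\begin{lemma}\label{Words}
Let $s(\alpha)\geq0$ be given for all finite words, with $S=\sum_\alpha s(\alpha)^2<\infty$. Then there is $C$ such that
each letter is the first letter of an infinite word all of whose finite subwords satisfy $s(\alpha)\leq C\theta^{|\alpha|}$.
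\end{lemma}

{\bf Proof.} Choose $L_0\geq2$ with $\sum_{L\geq L_0}S\theta^{-2L}(2/3)^{L-2}\leq1/2$. Call $\alpha$ {\it bad} if
$|\alpha|\geq L_0$ and $s(\alpha)>\theta^{|\alpha|}$. There are at most $S\theta^{-2L}$ bad words of length $L$. Let $N_n$
be the number of words of length $n$ that begin with the given letter and have no bad subword, and put $N_0=1$. Thus $N_1=1$.

We show by induction that $N_{n+1}\geq\frac32N_n$ for $n\geq1$. The words counted by $N_n$ have $2N_n$ extensions by one
letter. An extension not counted by $N_{n+1}$ ends with a bad word of some length $L$, and the part before it is counted
by $N_{n+1-L}$. By the induction hypothesis $N_{n+1-L}\leq(2/3)^{L-2}N_n$. So at most $N_n/2$ extensions are lost, as
required.

By K\"onig's lemma there is an infinite word with the given first letter and no bad subword. The finitely many words
shorter than $L_0$ are absorbed in the constant $C$. \qed

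\medskip
{\bf Proof of Proposition~\ref{TwoSheets}.} Suppose that some fiber has three points. The projection is open, so the
same holds for an open set of fibers. In this set choose an intersection point $v$ of two admissible lines with
$M(v)<\infty$. Three points of $B$ over $v$ give three different neighbors $e_1,e_2,e_3$ of the root $o=(v,0)$ in $T_v$.

The regular points of $V$ that lie in $B$ form a connected open subset of $V$. By Lemma~\ref{Grid} there is an admissible
path $\gamma_j$ from $v$ to a point $\zeta_j\in b\Omega$ along which the edge $oe_j$ continues to the edge
$(\zeta_j,\bar\zeta_j)$. This edge joins $(\zeta_j,0)$ to $(\zeta_j,1)$. Hence the symmetry of ${\cal G}$ that interchanges
the labels $0$ and $1$ maps the tree $T_{\zeta_j}$ to itself. Transporting this symmetry back by Lemma~\ref{Transport}, we
obtain an automorphism $r_j$ of $T_v$ that interchanges $o$ and $e_j$. The paths described along $\gamma_j$ by $z_a$
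and $z_{r_ja}$ end at the same point of $\C$. Therefore
\begin{equation}\label{Step}
\mathrm{dist}_\rho(z_a,z_{r_ja})\leq\ell_{\gamma_j}(a)+\ell_{\gamma_j}(r_ja),\qquad a\in T_v.
\end{equation}

For a word $\alpha=j_1\dots j_n$ put $r_\alpha=r_{j_1}\cdots r_{j_n}$ and $[\alpha]=r_\alpha o$. The vertices
$[\alpha j]=r_\alpha e_j$ with $j\neq j_n$, together with $[j_1\dots j_{n-1}]=r_\alpha e_{j_n}$, are three different
neighbors of $[\alpha]$. Since $T_v$ is a tree, the prefixes of a word trace a reduced chain, and different words give
different vertices. Consequently the numbers
$$s(\alpha)=\rho(z_{[\alpha]})\,|z'_{[\alpha]}|+\sum_{j=1}^3\ell_{\gamma_j}([\alpha])$$
are square summable. Take an infinite word provided by Lemma~\ref{Words}, and let $\alpha=j_1\dots j_n$ be one of its
prefixes. We have $[j_k\dots j_n]=r_{j_k}[j_{k+1}\dots j_n]$. Summing \eqref{Step} over $k$, we get
$$\mathrm{dist}_\rho(z_{[\alpha]},v)\leq s(\emptyset)+2\sum_{k=1}^ns(j_k\dots j_n)\leq s(\emptyset)+\frac{2C}{1-\theta}.$$
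So the points $z_{[\alpha]}$ stay in a bounded set, on which $\rho$ is bounded below. It follows that
$|z'_{[\alpha]}|\leq C'\theta^{|\alpha|}$.

Two such infinite words with different first letters give a reduced chain $(z_k)_{k\in\Z}$ with $z_0=v$. Its points with even
index are holomorphic germs at $v$, and those with odd index are antiholomorphic. Its edges thus form a moving chain
satisfying (ii), contrary to Proposition~\ref{NoChain}. \qed

\section{Proof of Theorem~\ref{Main}.}\label{Proof}

We may assume that $\Omega$ is not a disk. It remains to pass from $B$ to the whole curve $V$, and we begin with a lemma.

\begin{lemma}\label{Proper}
Let $D\subset\C$ be a domain, and let $X$ be an irreducible component of $V\cap(D\times\C)$ whose fibers over $D$ have
at most two points. Then the projection $X\to D$ is proper.
\end{lemma}

{\bf Proof.} Let $d\leq2$ be the largest number of points in a fiber, and let $D'$ be the set where it is attained. The
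projection is open, so $D'$ is open, and over $D'$ the fibers are given locally by $d$ holomorphic functions $w_j$.

Let $z_0\in D\cap\overline{D'}$, and choose $w_0$ with $(z_0,w_0)\notin V$. For a small disk $D_0$ around $z_0$ the
functions $y_j=1/(w_j-w_0)$ are bounded on $D_0\cap D'$. Put $\Theta=y_1$ if $d=1$, and $\Theta=y_1y_2(y_1-y_2)^2$ if $d=2$.
Since $X$ is closed in $D\times\C$, the function $\Theta$ tends to zero at the boundary points of $D'$ in $D_0$. By Rad\'o's
theorem its extension by zero is holomorphic in $D_0$. Hence $D\setminus D'$ is discrete in $D$, and the coefficients of
$\prod_j(y-y_j)$ extend holomorphically to $D_0$.

Suppose that $\prod_jy_j$ vanishes at $z_0$. Then every small $y\neq0$ is a root of this polynomial for some $z\in D_0$.
So for every large $w$ there is $z\in D_0$ with $(z,w)\in V$, and $g(w)=zw-f(z)=O(|w|)$. Then $g$ and $f$ are affine and
$\{\tau>0\}$ is a disk, which we have excluded. Therefore the $w_j$ are bounded near each $z_0\in D$. \qed

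\medskip
By Proposition~\ref{TwoSheets} and Lemma~\ref{Proper}, the projection $B\to W$ is proper and has at most two sheets. The set
$\{\bar w:(z,w)\in B\}$ is connected, lies in $O$ and contains $b\Omega$, so it lies in $W$. Hence the involution
$(z,w)\mapsto(\bar w,\bar z)$, which fixes $\Gamma$, maps $B$ to itself. A chain with all edges in $B$ will be called a
$B$-chain. At most two reduced $B$-chains of a given length start at any point, and $B$-chains can be continued along every
path in $W\setminus E$.

Let $K_n$ be the set of points joined to $K_0=\overline\Omega$ by a $B$-chain of length at most $n$. These are compact
subsets of $W$. Schwarz reflection shows that $K_0\subset\mathrm{int}\,K_1$, and openness of the projection then gives
$K_n\subset\mathrm{int}\,K_{n+1}$. Let $\delta=\mathrm{dist}(K_0,\C\setminus K_1)>0$. Define $\Lambda\geq0$ on $W\setminus E$ by
$$\Lambda(z)^2=\sum_{j\geq0}\frac1{(j+1)^2}\sum|z_j'|^2,$$
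where the inner sum runs over the reduced $B$-chains $z=z_0,\dots,z_j$ with $z_j\in K_1$. Put $\Lambda=0$ elsewhere. A change of
variables gives
$$\int_\C\Lambda^2dA\leq2\,\mathrm{area}(K_1)\sum_{j\geq0}(j+1)^{-2}<\infty.$$

Consider a line that avoids $E$, meets $\bigcup K_n$, and on which $\Lambda$ is square integrable. We claim that it lies in
$\bigcup K_n$. Otherwise it contains a segment $\gamma:[0,1]\to\C$ that starts in $\bigcup K_n$ and ends outside this set.
For large $n$ put $x_n=\sup\{x:\gamma([0,x])\subset K_n\}$, so that $x_n<x_{n+1}<1$. The point $\gamma(x_n)$ is joined to $K_0$ by a
reduced $B$-chain of length $j\leq n$. Continue this chain along $\gamma$. Its end $z_j$ must leave $\mathrm{int}\,K_1$ by the
time $x_{n+1}$, since otherwise $\gamma$ would remain in $K_{n+1}$ beyond that time. Thus $z_j$ travels a distance at
least $\delta$ inside $K_1$, and
$$\int_{\gamma([x_n,x_{n+1}])}\Lambda\,|dz|\geq\frac{\delta}{n+1}.$$
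Summing over $n$, we get $\int_\gamma\Lambda\,|dz|=\infty$, which contradicts the Cauchy--Schwarz inequality.

It follows that almost every horizontal line meeting $\Omega$ lies in $\bigcup K_n$. Then so does almost every vertical line,
and hence almost every horizontal line. Apply Lemma~\ref{Grid} to the lines contained in $W$, taking for $Y$ the set of all
regular points of $V$, which is connected by Proposition~\ref{Smooth}. We find that every regular point of $V$ over a node
is joined to $\Gamma$ through regular points over $W$, and so belongs to $B$. The nodes outside $E$ are dense and the projection is
open. Hence all fibers of $V$ over the $z$-plane have at most two points.

By Lemma~\ref{Proper} with $D=\C$, the curve $V$ is proper over the $z$-plane, and by symmetry also over the $w$-plane. Thus $V$ is
the zero set of $\psi=\prod_{j=1}^d(w-w_j(z))$, where $d\leq2$ and the coefficients are entire in $z$. Properness over the
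$w$-plane shows that all $w_j(z)$ tend to infinity with $z$. So the symmetric functions of the $1/w_j$ are holomorphic at
$z=\infty$, and the coefficients of $\psi$ are polynomials.

By the symmetry of $V$, the polynomial $\overline{\psi(\bar w,\bar z)}$ is a constant multiple of $\psi$. Therefore $\psi$ has
degree $d$ in $z$ as well, and the coefficient of $z^d$ does not depend on $w$. As $d\leq2$, the total degree of $\psi$ is at most
two. The Jordan curve $b\Omega$ thus lies on a real conic, and so it is an ellipse. \qed

\medskip
{\bf Proof of Corollary~\ref{Cor}.}

Let $A^2$ be the Bergman space of $\Omega$, let $\Pi$ be the orthogonal projection onto it, and let $S$ be multiplication
by $z$ in $A^2$. Polynomials are dense in $A^2$, because $\Omega$ is a Jordan domain. So the hypothesis says that $S^*$ maps
polynomials to polynomials. Hence $\Pi(\bar z^bz^a)=(S^*)^bz^a$ is a polynomial for all $a,b$.

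Let $p$ be a real polynomial, and let $u$ solve the Dirichlet problem with data $p$. Then $p-u\in W^{1,2}_0(\Omega)$, so
$\partial(p-u)/\partial z$ is orthogonal to $A^2$. Thus $\partial u/\partial z=\Pi(\partial p/\partial z)$ is a polynomial.
Since $u$ is real, it is a harmonic polynomial, and Theorem~\ref{Main} applies. \qed

\begin{thebibliography}{WIDT}
\small
\bibitem[B]{B} A. Beurling, Sur les fonctions limites quasi analytiques des fractions rationnelles,
Eighth Scandinavian Math. Congress, Stockholm, 1934, 199--210.
\bibitem[CS]{CS} M. Chamberland, D. Siegel, Polynomial solutions to Dirichlet problems,
Proc. Amer. Math. Soc. 129 (2001), 211--217.
\bibitem[E]{E} P. Ebenfelt, Singularities encountered by the analytic continuation of solutions to Dirichlet's problem,
Complex Variables 20 (1992), 75--91.
\bibitem[HP]{HP} G.M. Henkin, P.L. Polyakov, Inversion formulas for complex Radon transform on projective varieties and
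boundary value problems for systems of linear PDE, arXiv preprint, June 2011.
\bibitem[HS]{HS} L.J. Hansen, H.S. Shapiro, Functional equations and harmonic extensions,
Complex Variables 24 (1994), 121--129.
\bibitem[KL]{KL} D. Khavinson, E. Lundberg, Linear Holomorphic Partial Differential Equations and Classical Potential
Theory, Amer. Math. Soc., Providence, 2018.
\bibitem[KS]{KS} D. Khavinson, H.S. Shapiro, Dirichlet's problem when the data is an entire function,
Bull. London Math. Soc. 24 (1992), 456--468.
\bibitem[KSt]{KSt} D. Khavinson, N. Stylianopoulos, Recurrence relations for orthogonal polynomials and algebraicity of
solutions of the Dirichlet problem, Around the Research of Vladimir Maz'ya II, Springer, 2010, 219--228.
\bibitem[L]{L} E. Lundberg, Dirichlet's problem and complex lightning bolts,
Comput. Methods Funct. Theory 9 (2009), 111--125.
\bibitem[LR]{LR} E. Lundberg, H. Render, The Khavinson--Shapiro conjecture and polynomial decompositions,
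J. Math. Anal. Appl. 376 (2011), 506--513.
\bibitem[M]{M} J.S. Miller, Two notes on subshifts, Proc. Amer. Math. Soc. 140 (2012), 1617--1622.
\bibitem[Ma]{Ma} A. Martineau, \'Equations diff\'erentielles d'ordre infini, Bull. Soc. Math. France 95 (1967), 109--154.
\bibitem[Mi]{Mi} J. Milnor, Dynamics in One Complex Variable, 3rd ed., Princeton University Press, 2006.
\bibitem[Pr]{Pr} F. Przytycki, Riemann map and holomorphic dynamics, Invent. Math. 85 (1986), 439--455.
\bibitem[PS]{PS} M. Putinar, N. Stylianopoulos, Finite-term relations for planar orthogonal polynomials,
Complex Anal. Oper. Theory 1 (2007), 447--456.
\bibitem[R]{R} H. Render, Real Bargmann spaces, Fischer decompositions, and sets of uniqueness for polyharmonic functions,
Duke Math. J. 142 (2008), 313--352.
\bibitem[RS]{RS} W.T. Ross, H.S. Shapiro, Generalized Analytic Continuation, Amer. Math. Soc., Providence, 2002.
\end{thebibliography}
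\end{document}
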